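\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lm}{\mathsf{L}}
\newcommand{\Rm}{\mathsf{R}}
\newcommand{\cb}{\mathrm{cb}}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The local lifting property for groups acting on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A countable group is said to have the \emph{local lifting property} (LLP) if its maximal $C^*$-algebra does. We determine which groups acting on trees with amenable stabilizers have the LLP: they are exactly those whose \emph{reduced} $C^*$-algebra has the completely contractive approximation property. We also characterize the LLP for all groups built by repeated amalgamation over amenable subgroups, amenable extensions and increasing unions. For these groups it is equivalent to the lifting property, and it implies a-T-menability, weak amenability and exactness.
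\end{abstract}

\maketitle

\section{Introduction}

A unital $C^*$-algebra $A$ has the \emph{lifting property} (LP) if every unital completely positive (ucp) map from $A$ to a quotient $B/J$ lifts to a ucp map into $B$. It has Kirchberg's \emph{local lifting property} (LLP) if such lifts exist on each finite-dimensional operator system in $A$. We say that a countable discrete group $G$ has one of these properties if its maximal group algebra $C^*(G)$ does.

The classical examples are amenable groups \cite{CE} and free groups \cite{Kir94}. Fournier-Facio and Willett \cite{FFW} recently added three-manifold groups, limit groups and virtually free-by-cyclic groups, among others. Failure of the LLP has been deduced from property (T) and its relative version \cite{Thom,ISW}, from embedded expanders \cite{BEW}, and from the presence of $F_2\times F_2$ \cite{Ioana,Roydor}.

These results give sufficient conditions on each side, but do not say what the LLP means for a group. Buss, Echterhoff and Willett asked whether it implies exactness \cite[Section 7]{BEW}, and whether it can hold for a group that is not a-T-menable \cite[Remark 4.9]{BEW}. It is asked in \cite[Question 1.9]{FFW} whether it can coexist with property (T) relative to an infinite subgroup.

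Our goal is to characterize the LLP, and to answer these questions, for groups that split over amenable subgroups. Write $L(H)$ for the von Neumann algebra of a group $H$. An \emph{invariant mean} on $L(H)$ is a state $m$ with $m(\lambda(h))=1$ for all $h\in H$. Our first result links the maximal and the reduced group algebra.

\begin{theorem}\label{thm A}
Let $G$ be the fundamental group of a countable connected graph of countable amenable groups, with vertex groups $G_v$ and edge groups $G_e$. The following are equivalent.
\begin{enumerate}
\item $C^*(G)$ has the LLP.
\item $C^*(G)$ has the LP.
\item $C^*_r(G)$ has the completely contractive approximation property; that is, $G$ is weakly amenable with constant one.
\item There are invariant means $m_v$ on the algebras $L(G_v)$ such that, for each edge $e$, the means at its two ends restrict to the same state on $L(G_e)$.
\end{enumerate}
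\end{theorem}

Our second result allows the splitting to be iterated. Let $\E$ be the smallest class of countable groups that contains the trivial group and is closed under the following operations:
\begin{enumerate}
\item[(E1)] amalgamated free products and HNN extensions over amenable subgroups;
\item[(E2)] passing from a normal subgroup $N$ to $G$, when $G/N$ is amenable;
\item[(E3)] increasing unions.
\end{enumerate}
This class contains the groups in Theorem \ref{thm A}. It also contains virtually free-by-cyclic groups, limit groups and fundamental groups of closed three-manifolds. Some of its members, such as $\Z^2\rtimes SL_2(\Z)$, are neither a-T-menable nor weakly amenable.

\begin{theorem}\label{thm B}
For $G$ in $\E$, the following are equivalent.
\begin{enumerate}
\item $G$ has the LLP.
\item $G$ has the LP.
\item $G$ has a unitary representation with almost invariant vectors whose restriction to each amenable subgroup is contained in a multiple of the regular representation.
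\end{enumerate}
If these conditions hold, then $G$ is a-T-menable and weakly amenable with constant one. In particular, $G$ is then exact, and does not have property (T) relative to any infinite subgroup.
\end{theorem}

We do not settle the questions above for arbitrary groups. In particular, we do not decide whether an infinite group with property (T) can have the LLP.

Section \ref{sec prelim} collects the results we quote. In Section \ref{sec random} we show that any surjection onto a group in $\E$ has invariant random sections that are multiplicative with high probability. Matching approximations along an amenable subgroup is familiar from work on hyperlinearity and soficity of amalgams \cite{BDJ,ES,Paunescu}. Our notion can be seen as a weakening of approximate treeability \cite{GST}.

In Section \ref{sec approx} we use the LLP to turn random sections into completely positive ones, through which $G$ inherits the approximation properties of a free group. This is close in spirit to Popa's study of vanishing cohomology \cite{Popa}, where untwisting the cocycle action given by a free presentation has similar consequences. The transfer of multipliers by squares of Fourier coefficients goes back to Choda \cite{Choda} and Haagerup \cite{Haa16}.

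In Section \ref{sec subgroups} we use percolation on a tree to control the resulting representations on amenable subgroups, and prove Theorem \ref{thm B}. Theorem \ref{thm A} and some applications are in Section \ref{sec means}. The passage from multipliers to states there follows an idea of Ozawa and Popa \cite{OP}. Section \ref{sec questions} lists what remains open.

\section{Preliminaries on lifting and approximation properties}\label{sec prelim}

All groups are countable and discrete, with identity element $1$, and all representations are unitary. The left and right regular representations are $\lambda$ and $r$, so $r(g)\delta_h=\delta_{hg^{-1}}$. We say that a representation of $G$ is \emph{regular on} a subgroup $C$ if its restriction to $C$ is contained in a multiple of $\lambda_C$. This depends only on the conjugacy class of $C$.

Free groups have the LP \cite{Kir94}. Among separable unital $C^*$-algebras, the LP is preserved by tensoring with nuclear algebras \cite{Kir93} and by unital full free products \cite{Boca}. For separable $A$, the liftable ucp maps $A\to B/J$ form a point-norm closed set \cite{Arveson}. This has the following immediate consequence.

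\begin{lemma}\label{factor}
Let $A$ be separable and unital. Suppose that the identity map of $A$ is a point-norm limit of compositions of ucp maps $A\to A_n\to A$, where each $A_n$ has the LP. Then $A$ has the LP. \qed
\end{lemma}

The next lemma is known (see \cite{FFW}); we include the short proof.

\begin{lemma}\label{easy LP}
The LP is preserved by the operations \textup{(E2)} and \textup{(E3)}.
\end{lemma}

\begin{proof}
For $H\leq G$, let $E_H\colon C^*(G)\to C^*(H)$ be the canonical conditional expectation. These maps and Lemma \ref{factor} deal with (E3).

For (E2), let $T\subseteq G/N$ be finite, and lift each $x\in T$ to $s(x)\in G$. The formulas
$$
a\mapsto \big[E_N(s(x)^{-1}as(y))\big]_{x,y\in T},\qquad [a_{xy}]\mapsto \frac1{|T|}\sum_{x,y}s(x)a_{xy}s(y)^{-1}
$$
define ucp maps $C^*(G)\to M_{|T|}(C^*(N))\to C^*(G)$. Their composition multiplies $g\in G$ by $|gT\cap T|/|T|$. Now let $T$ run through a F\o lner sequence.
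\end{proof}

The only consequence of the LLP that we use is the following result of Ioana, Spaas and Wiersma. A tracial von Neumann algebra is called \emph{embeddable} if it has a trace-preserving embedding into an ultrapower of the hyperfinite II$_1$ factor.

\begin{theorem}[{\cite[Corollary 1.7]{ISW}}]\label{isw}
Let $M_n$ be tracial von Neumann algebras, and let $v_n\colon G\to \mathcal U(M_n)$ satisfy $\|v_n(g)v_n(h)-v_n(gh)\|_2\to0$ for all $g,h\in G$. Assume that $G$ has the LP, or that $G$ has the LLP and each $M_n$ is embeddable. Then there are ucp maps $\sigma_n\colon C^*(G)\to M_n$ with $\|\sigma_n(g)-v_n(g)\|_2\to 0$ for all $g\in G$.
\end{theorem}

\begin{remark}\label{embeddable}
Embeddability is preserved by free products amalgamated over hyperfinite subalgebras \cite[Corollary 4.5]{BDJ}, and by increasing unions. Hence $L^\infty(X)\rtimes F$ is embeddable for any measure-preserving action of a free group $F$ on a standard probability space. Indeed, it is a free product of algebras $L^\infty(X)\rtimes\Z$ amalgamated over $L^\infty(X)$.
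\end{remark}

The Herz--Schur norm of $\varphi\colon G\to\mathbb C$ is characterized as follows: $\|\varphi\|_\cb\leq1$ if and only if
$$
\varphi(x^{-1}y)=\langle \xi(y),\eta(x)\rangle
$$
for some maps $\xi,\eta$ from $G$ to the unit ball of a Hilbert space. The constant $\Lambda(G)$ is the infimum of those $c$ for which the function $1$ is a pointwise limit of finitely supported functions of Herz--Schur norm at most $c$. The group is \emph{weakly amenable} if $\Lambda(G)<\infty$. It is \emph{a-T-menable} if $1$ is a pointwise limit of positive definite functions in $c_0(G)$.

Free groups are a-T-menable and have $\Lambda=1$. Weakly amenable groups are exact. Finally, $\Lambda(G)=1$ if and only if $C^*_r(G)$ has the completely contractive approximation property. See \cite[Chapter 12]{BO} for all of this.

\section{Random sections}\label{sec random}

\begin{definition}
Let $q\colon\Gamma\to G$ be a surjective homomorphism. A \emph{random section} of $q$ is a random map $p\colon G\times G\to\Gamma$ with $q(p(x,y))=x^{-1}y$ for all $x,y$, whose law is invariant under the action
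$$
(gp)(x,y)=p(g^{-1}x,g^{-1}y)
$$
of $G$. We say that $p$ is \emph{multiplicative} at $(x_0,x_1,x_2)\in G^3$ if
$$
p(x_0,x_1)p(x_1,x_2)=p(x_0,x_2).
$$
The map $q$ \emph{splits asymptotically} if, for each finite subset of $G^3$ and each $\varepsilon>0$, some random section is multiplicative on that subset with probability at least $1-\varepsilon$.
\end{definition}

Two constructions will be used repeatedly. First, let $H\leq G$, and take a random section of $q^{-1}(H)\to H$. Placing an independent copy on each left coset of $H$ gives a random map $p^H$, defined on the pairs $(x,y)$ with $xH=yH$. Its law does not depend on the choice of coset representatives, so it is $G$-invariant.

Second, let $T\subseteq G$ be finite and non-empty. Give the elements of $G$ independent uniform labels in $[0,1]$, and let $z(x)$ be the element of $xT$ with the smallest label. This construction is equivariant, and
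\begin{equation}\label{pointer}
\mathbb P[z(x)=z(xc)]=\frac{|T\cap cT|}{|T\cup cT|}.
\end{equation}
Different random objects are always chosen independently.

\begin{lemma}\label{labels}
Let $G=\langle S\mid R\rangle$ be a countable presentation. Suppose that for each finite $R_0\subseteq R$ and $\varepsilon>0$ there is a $G$-invariant random labelling $k(x,s)\in q^{-1}(s)$ of the edges $x\to xs$ of the Cayley graph with the following property. With probability at least $1-\varepsilon$, the labels multiply to $1$ around each loop at $1$ given by an element of $R_0$. Then $q$ splits asymptotically.
\end{lemma}

\begin{proof}
Here an edge traversed backwards contributes the inverse of its label. Fix a word for each element of $G$. Let $p(x,y)$ be the product of the labels along the path from $x$ that spells the word for $x^{-1}y$. This is a random section.

The loop formed by the three paths belonging to a triple is freely equal to a finite product of conjugates of relator loops and their inverses. So $p$ is multiplicative at the triple once finitely many specified relator loops have trivial product. By invariance, the probability that a relator loop has trivial product does not depend on its base point. The result follows.
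\end{proof}

\begin{proposition}\label{split amalgam}
Let $G$ be an amalgam $A*_CB$, or an HNN extension
$$
\langle A,t\mid ct=t\theta(c),\ c\in C\rangle,
$$
where $C$ is amenable. Let $q\colon\Gamma\to G$ be a surjection. Suppose that $q^{-1}(A)\to A$, and in the first case also $q^{-1}(B)\to B$, split asymptotically. Then so does $q$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{labels} to the usual presentation. Its relators are the multiplication tables of the vertex groups, together with one relator for each $c\in C$.

Given finitely many relators, first choose a F\o lner set $T\subseteq C$ for which \eqref{pointer} is close to one for the relevant $c$. Then choose $p^A$ and $p^B$. Once $T$ is fixed, only finitely many triples can occur in the computations below at $x=1$. We may therefore arrange that $p^A$ and $p^B$ are multiplicative at all of them with probability close to one.

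For the amalgam, put $\gamma(x)=p^A(x,z(x))\,p^B(x,z(x))^{-1}$, which lies in $\ker q$. For $a\in A$ and $b\in B$ define
$$
k(x,a)=p^A(x,xa),\qquad k(x,b)=\gamma(x)\,p^B(x,xb)\,\gamma(xb)^{-1}.
$$
The relevant relators of $A$ and $B$ hold with high probability. Let $c\in C$ and $y=xc$, and suppose that $z(x)=z(y)=z$. If both sections are multiplicative at $(x,y,z)$, then the label of $c$ as a generator from $B$ is
$$
p^A(x,z)\,p^B(x,z)^{-1}p^B(x,y)\,p^B(y,z)\,p^A(y,z)^{-1}=p^A(x,z)\,p^A(y,z)^{-1}=p^A(x,y).
$$
This is its label as a generator from $A$.

For the HNN extension, fix $\tilde t\in q^{-1}(t)$, and define
$$
k(x,a)=p^A(x,xa),\qquad k(x,t)=p^A(x,z(x))\;\tilde t\;p^A(xt,z(x)t)^{-1}.
$$
This makes sense because $z(x)t\in xt\,\theta(C)$, and one has $q(k(x,t))=t$. Let $y=xc$ and $z(x)=z(y)=z$ as before. If $p^A$ is multiplicative at $(x,y,z)$ and at $(xt,yt,zt)$, then both $k(x,c)k(y,t)$ and $k(x,t)k(xt,\theta(c))$ are equal to $p^A(x,z)\,\tilde t\,p^A(yt,zt)^{-1}$.
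\end{proof}

\begin{corollary}\label{E splits}
Every surjection onto a group in $\E$ splits asymptotically.
\end{corollary}

\begin{proof}
The stated property holds for the trivial group, and it is preserved by (E1) thanks to Proposition \ref{split amalgam}. For the other two operations, fix a surjection $q\colon \Gamma\to G$ and a set-theoretic section $j$ of it.

If $G$ is an increasing union of subgroups $H_n$ with the property, use $p^{H_n}(x,y)$ where it is defined, and $j(x^{-1}y)$ elsewhere.

For (E2), take a F\o lner set $T\subseteq G/N$ with lifts $s(u)\in G$ for $u\in T$, and label the elements of $G/N$ at random. Put $z(x)=xs(u)$, where $u\in T$ minimizes the label of $(xN)u$. Define
$$
p(x,y)=j(x^{-1}z(x))\;p^N(z(x),z(y))\;j(y^{-1}z(y))^{-1}
$$
if $z(x)N=z(y)N$, and $p(x,y)=j(x^{-1}y)$ otherwise. Given finitely many triples $(x_0,x_1,x_2)$, formula \eqref{pointer} in $G/N$ lets us choose $T$ so that, with high probability, the points $z(x_i)$ lie in one coset of $N$. The triples $(z(x_0),z(x_1),z(x_2))$ then range over a finite set, and we choose $p^N$ accordingly.
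\end{proof}

\section{Connections with a-T-menability and weak amenability}\label{sec approx}

Corollary \ref{E splits} applies to $\Z^2\rtimes SL_2(\Z)$, so asymptotic splitting alone does not give either property in the title of this section. Together with a lifting property, it gives both.

\begin{theorem}\label{transfer}
Let $q\colon\Gamma\to G$ split asymptotically. Assume that $G$ has the LP, or that $G$ has the LLP and $\Gamma$ is free. Then:
\begin{enumerate}
\item there are ucp maps $\Phi_n\colon C^*(G)\to C^*(\Gamma)$ with $q\circ\Phi_n\to\mathrm{id}$ in the point-norm topology;
\item if $\Gamma$ is a-T-menable, then so is $G$;
\item $\Lambda(G)\leq\Lambda(\Gamma)$.
\end{enumerate}
\end{theorem}

We keep these hypotheses until the end of the proof. In a crossed product by $\Gamma$, we write $u_w$ for the canonical unitaries. We write $P_w$ for the projection of the $L^2$-space onto its Fourier component at $w\in\Gamma$.

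\begin{lemma}\label{sigma}
There are measure-preserving actions of $\Gamma$ on standard probability spaces $X_n$, and ucp maps $\sigma_n\colon C^*(G)\to M_n=L^\infty(X_n)\rtimes\Gamma$, such that for all $g\in G$
$$
P_w\sigma_n(g)=0\ \text{ unless } q(w)=g,\qquad\text{and}\qquad \|\sigma_n(g)\|_2\to1 .
$$
\end{lemma}

\begin{proof}
Choose a sequence of random sections that are multiplicative at each fixed triple with probability tending to one. Let $X_n$ be the space $\Gamma^{G\times G}$ with the law of the $n$th section, and let $\Gamma$ act on it through $q$. Put
$$
v_n(g)=\sum_{q(w)=g}1_{\{p(1,g)=w\}}\,u_w .
$$
As $\ker q$ acts trivially on $X_n$, this is a unitary in $M_n$. If $q(w)=g$, then conjugation by $u_w$ takes $1_{\{p(1,h)=w'\}}$ to $1_{\{p(g,gh)=w'\}}$. Therefore
$$
\|v_n(g)v_n(h)-v_n(gh)\|_2^2=2\,\mathbb P\big[p(1,g)p(g,gh)\neq p(1,gh)\big]\to0 .
$$
Theorem \ref{isw} and Remark \ref{embeddable} give ucp maps $\sigma_n'$ with $\|\sigma'_n(g)-v_n(g)\|_2\to0$.

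Let $\Delta\colon M_n\to M_n\bar\otimes L(G)$ be the normal $*$-homomorphism that sends $au_w$ to $au_w\otimes\lambda(q(w))$ for $a\in L^\infty(X_n)$. Its range commutes with $1\otimes r(G)$. Hence the function
$$
g\mapsto\Delta(\sigma_n'(g))(1\otimes r(g))
$$
is positive definite. Applying the vector state of $\delta_1$ to the second factor gives a ucp map $\sigma_n\colon C^*(G)\to M_n$ with
$$
\sigma_n(g)=\sum_{q(w)=g}P_w\sigma'_n(g).
$$
The projection $\sum_{q(w)=g}P_w$ fixes $v_n(g)$, so $\|\sigma_n(g)-v_n(g)\|_2\to0$.
\end{proof}

Fix $n$, and drop it from the notation. Define
$$
\mu_g(w)=\|P_w\sigma(g)\|_2^2 .
$$
This is a measure on $q^{-1}(g)$ with total mass $\|\sigma(g)\|_2^2\leq1$.

Let $\N=\B(\ell^2)\bar\otimes M$, with its trace $\Tr\otimes\tau$. Then $\N=\D\rtimes\Gamma$, where $\D=\B(\ell^2)\bar\otimes L^\infty(X)$. Put $f=e_{11}\otimes1\in\D$. There is a homomorphism $\pi\colon G\to\mathcal U(\N)$ with
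\begin{equation}\label{dilation}
f\pi(g)f=e_{11}\otimes\sigma(g).
\end{equation}
To see this, take the Stinespring dilation of $\sigma$ on a countably generated Hilbert $M$-module $M\oplus E$. Add the trivial representation on the standard module $\ell^2(M)$, and use Kasparov's stabilization theorem to identify $E\oplus\ell^2(M)$ with $\ell^2(M)$. See \cite[Chapters 5 and 6]{Lance}.

On $L^2(\N)$ put $\Lm(a)\zeta=a\zeta$ and $\Rm(a)\zeta=\zeta a^*$. Let $\rho$ be a representation of $\Gamma$ on $H_\rho$. On $L^2(\N)\otimes H_\rho\otimes\ell^2(G)$ consider
$$
W=\sum_{w\in\Gamma}P_w\otimes\rho(w)\otimes\lambda(q(w)),\qquad \Rm'(a)=W^*(\Rm(a)\otimes1\otimes1)W .
$$
The operators $\Rm(d)$ with $d\in\D$ commute with each $P_w$, and $\Rm(u_w)P_{w'}=P_{w'w^{-1}}\Rm(u_w)$. It follows that
\begin{equation}\label{twisted}
\Rm'(d)=\Rm(d)\otimes1\otimes1,\qquad \Rm'(u_w)=\Rm(u_w)\otimes\rho(w)\otimes\lambda(q(w)).
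\end{equation}
These operators generate the von Neumann algebra $\Rm'(\N)$. So $\Rm'(\N)$ commutes with $\Lm(\N)\otimes 1\otimes r(G)$, and we obtain a representation of $G$ by setting
$$
\Pi_\rho(g)=\big(\Lm(\pi(g))\otimes1\otimes r(g)\big)\,\Rm'(\pi(g)).
$$

\begin{lemma}\label{coefficient}
Let $V$ be the isometry $\eta\mapsto f\otimes\eta\otimes\delta_1$ defined on $H_\rho$. Then
$$
V^*\Pi_\rho(g)V=\sum_w\mu_g(w)\rho(w).
$$
\end{lemma}

\begin{proof}
Since $WV=V$, we have
$$
\Rm'(\pi(g))V\eta=\sum_wP_{w^{-1}}\big(f\pi(g)^*\big)\otimes\rho(w)\eta\otimes\delta_{q(w)} .
$$
The coefficient $\langle\Pi_\rho(g)V\eta,V\eta'\rangle$ is the inner product of this vector with $\pi(g)^*f\otimes\eta'\otimes\delta_g$. It is therefore equal to
$$
\sum_{q(w)=g}\big\langle P_{w^{-1}}(f\pi(g)^*),\pi(g)^*f\big\rangle\,\langle\rho(w)\eta,\eta'\rangle .
$$
The projection $P_{w^{-1}}$ commutes with $\Lm(f)$ and $\Rm(f)$. By \eqref{dilation}, the first factor in each term is thus $\|P_{w^{-1}}(\sigma(g)^*)\|_2^2=\mu_g(w)$.
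\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Apply Lemma \ref{coefficient} to a faithful representation of $C^*(\Gamma)$. It shows that
$$
\Phi(g)=\sum_w\mu_g(w)\,w
$$
defines a ucp map $C^*(G)\to C^*(\Gamma)$. As $q(\Phi(g))=\|\sigma(g)\|_2^2\,g$, part (1) follows on letting $n\to\infty$.

For a bounded function $\varphi$ on $\Gamma$, put $\tilde\varphi(g)=\sum_w\mu_g(w)\varphi(w)$. Then
$$
|\tilde\varphi(g)|\leq\sup_{q(w)=g}|\varphi(w)| .
$$
So $\tilde\varphi$ has finite support, or vanishes at infinity, whenever $\varphi$ does. If $\varphi_i\to1$ boundedly and pointwise, then $\tilde\varphi_i(g)\to\|\sigma(g)\|_2^2$, which is close to one for large $n$. By Lemma \ref{coefficient}, $\tilde\varphi$ is positive definite whenever $\varphi$ is. This proves (2).

For (3) it remains to show that $\|\tilde\varphi\|_\cb\leq\|\varphi\|_\cb$. The Fourier multiplier $T_\varphi$ on $M$, given by $au_w\mapsto\varphi(w)au_w$, has completely bounded norm at most $\|\varphi\|_\cb$. With the unit vectors $\zeta_x=f\pi(x)^*\in L^2(\N)$, formula \eqref{dilation} gives
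\begin{align*}
\tilde\varphi(x^{-1}y)&=\tau\big(T_\varphi(\sigma(x^{-1}y))\,\sigma(y^{-1}x)\big)\\
&=\big\langle\Lm\big(1\otimes T_\varphi(\sigma(x^{-1}y))\big)\zeta_y,\zeta_x\big\rangle .
\end{align*}
By the factorization theorem for completely bounded maps, we can write
$$
\Lm(1\otimes T_\varphi(\sigma(g)))=V_1^*\pi'(g)V_2,
$$
where $\pi'$ is a representation of $G$ and $\|V_1\|\|V_2\|\leq\|\varphi\|_\cb$. Hence $\tilde\varphi(x^{-1}y)=\langle\pi'(y)V_2\zeta_y,\pi'(x)V_1\zeta_x\rangle$, which gives the bound.
\end{proof}

The following application is not restricted to the class $\E$.

\begin{corollary}
Let $G$ be an amalgam or HNN extension of a-T-menable groups over an amenable subgroup. If $G$ has the LP, then $G$ is a-T-menable.
\end{corollary}

\begin{proof}
Take $\Gamma=A*B$ or $\Gamma=A*\Z$, which is a-T-menable \cite[Chapter 6]{CCJJV}. The natural map $\Gamma\to G$ splits over the vertex groups. So Proposition \ref{split amalgam} and Theorem \ref{transfer} apply.
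\end{proof}

\section{Passing to amenable subgroups}\label{sec subgroups}

Even within $\E$, a-T-menability is not enough for the LLP; see Example \ref{lamplighter}. To get a converse to Theorem \ref{transfer}, we need more information about the representations $\Pi_\rho$.

\begin{theorem}\label{regular}
Let $G$ have the LLP, and let $q\colon F\to G$ split asymptotically, where $F$ is free. Then $G$ has a representation with almost invariant vectors that is regular on every amenable subgroup.
\end{theorem}

\begin{proof}
Let $s_1,s_2,\dots$ be a finite or infinite basis of $F$. Let $\ell$ be the word length in which $s_i$ has weight $i$. Fix $0<\kappa<1$. In the Cayley tree of $F$, keep each edge $\{w,ws_i\}$ independently with probability $\kappa^i$.

Let $\Omega$ be the space of non-empty subtrees. For a Borel set $Z\subseteq\Omega$, let $\nu(Z)$ be the expected number of percolation clusters that belong to $Z$. This measure is $F$-invariant. For each $o\in F$, its restriction to $\{K\in\Omega:o\in K\}$ is the law of the cluster of $o$.

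Let $\rho$ be the representation of $F$ on $L^2(\Omega,\nu)$, and let $\eta$ be the indicator function of $\{K:1\in K\}$. Then $\langle\rho(w)\eta,\eta\rangle=\kappa^{\ell(w)}$. In the notation of Section \ref{sec approx},
$$
\langle\Pi_\rho(g)V\eta,V\eta\rangle=\sum_w\mu_g(w)\kappa^{\ell(w)} .
$$
This tends to one if we let first $\kappa\to1$ and then $n\to\infty$. So a countable direct sum of representations $\Pi_\rho$ has almost invariant vectors. It remains to prove that each $\Pi_\rho$ is regular on each amenable subgroup $C\leq G$.

\emph{Step 1: averaging over $C$.} For $S\subseteq F$, put $Q(S)=\sum_{w\in S}P_{w^{-1}}$. Let $\Theta(S)$ be the weak operator average of
$$
c\mapsto\Lm(\pi(c))\,Q(S)\,\Lm(\pi(c))^*
$$
with respect to a left invariant mean on $C$. Then $\Theta$ is a finitely additive measure on $F$ whose values are positive operators on $L^2(\N)$, and $\Theta(F)=1$. Its values commute with $\Lm(\pi(C))$ and with $\Rm(\D)$. Moreover,
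\begin{equation}\label{covariance}
\Rm(u_w)\Theta(S)\Rm(u_w)^*=\Theta(wS),
\end{equation}
because the same holds for $Q$.

\emph{Step 2: projecting to a cluster.} For adjacent $v,v'\in F$, let $S(v,v')$ be the set of vertices closer to $v'$ than to $v$. For $v\in K\in\Omega$, define
$$
D_v(K)=1-\sum_{v'\in K,\ v'\sim v}\Theta(S(v,v')).
$$
Put $D_v(K)=0$ if $v\notin K$. The sets in the sum are disjoint, so it converges strongly and $D_v(K)\geq0$. One can think of $D_v(K)$ as the mass that the nearest point projection onto $K$ sends to $v$. We claim that no mass escapes to infinity:
\begin{equation}\label{total}
\sum_{v\in F}D_v(K)=1\quad\text{for almost every }K.
\end{equation}

It suffices to check this on $\{K:o\in K\}$ for a fixed $o\in F$. Let $d$ be the graph distance. Let $S_v$ be the set of vertices whose geodesic from $o$ contains $v$, so that $S_o=F$. If $v\in K$ and $v\neq o$, then the neighbour of $v$ towards $o$ lies in $K$, and it contributes $\Theta(F\setminus S_v)$ to the sum above. Hence for all $v\in K$,
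$$
D_v(K)=\Theta(S_v)-\sum_{\substack{v'\in K,\ v'\sim v\\ d(o,v')=d(o,v)+1}}\Theta(S_{v'}).
$$
Put $B_j(K)=\sum_{v\in K,\,d(o,v)=j}\Theta(S_v)$, which is at most $1$. Summing the last identity gives
$$
\sum_{d(o,v)<j}D_v(K)=1-B_j(K).
$$
In particular, $B_j(K)$ decreases with $j$. A vertex at distance $j$ from $o$ lies in the cluster of $o$ with probability at most $\kappa^j$, and the sets $S_v$ with $d(o,v)=j$ are disjoint. So for $\zeta\in L^2(\N)$,
$$
\int_{\{o\in K\}}\langle B_j(K)\zeta,\zeta\rangle\,d\nu(K)\leq\kappa^j\|\zeta\|^2 .
$$
Since $L^2(\N)$ is separable, $B_j(K)\to0$ strongly for almost every $K$. This proves \eqref{total}.

\emph{Step 3: a covariant measure on $G$.} Regard $D_v$ as a decomposable operator on $L^2(\N)\otimes L^2(\Omega)$. By \eqref{covariance}, conjugation by $\Rm(u_w)\otimes\rho(w)$ takes $D_v$ to $D_{wv}$. Let $E_h$ be the projection onto $\mathbb C\delta_h\subseteq\ell^2(G)$, and put
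$$
O_h=\sum_{v\in F}D_v\otimes E_{q(v)h}\qquad(h\in G).
$$
These operators are positive, and $\sum_hO_h=1$ by \eqref{total}. They commute with the generators \eqref{twisted} of $\Rm'(\N)$, and with $\Lm(\pi(C))\otimes1\otimes1$. Consequently
$$
\Pi_\rho(c)\,O_h\,\Pi_\rho(c)^*=O_{hc^{-1}}\qquad(c\in C).
$$
It follows that $\xi\mapsto\sum_hO_h^{1/2}\xi\otimes\delta_h$ is an isometry that intertwines $\Pi_\rho|_C$ with $(\Pi_\rho\otimes r)|_C$. By Fell absorption, the latter is a multiple of $\lambda_C$.
\end{proof}

For the converse, the edge groups need not be amenable.

\begin{proposition}\label{converse}
Let $G$ be the fundamental group of a countable connected graph of groups whose vertex groups have the LP. Suppose that $G$ has a representation $\pi$ with almost invariant vectors that is regular on every edge group. Then $G$ has the LP.
\end{proposition}

\begin{proof}
The fundamental group of a finite connected subgraph embeds in $G$, and can be built one edge at a time. By Lemma \ref{easy LP} and induction, we may thus assume that $G$ is $A*_CB$ or $\langle A,t\mid ct=t\theta(c)\rangle$.

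Let $\Gamma$ be $A*B$ or $A*\langle\tilde t\rangle$ accordingly, with quotient map $q\colon\Gamma\to G$. Then $\Gamma$ has the LP. The inclusion of $C$ in $G$ has two homomorphic lifts $\alpha,\beta\colon C\to\Gamma$. Here $\alpha$ is the inclusion in $A$. The map $\beta$ is the inclusion in $B$ in the first case, and $c\mapsto\tilde t\theta(c)\tilde t^{-1}$ in the second.

We may assume that $\pi$ acts on a separable space $H$. After adding infinitely many copies of $\lambda_G$, we may also assume that $\pi|_C$ is a multiple of $\lambda_C$. So there are projections $(Y_d)_{d\in C}$ with sum one and $\pi(c)Y_d\pi(c)^*=Y_{cd}$. On the Hilbert module $H\otimes C^*(\Gamma)$, consider the representation $\Sigma_0(w)=\pi(q(w))\otimes w$ of $\Gamma$ and the unitary
$$
U=\sum_{d\in C}Y_d\otimes\alpha(d)\beta(d)^{-1}.
$$
For $c\in C$ we compute
$$
U\Sigma_0(\beta(c))U^*=\sum_d\pi(c)Y_d\otimes\alpha(cd)\beta(cd)^{-1}\beta(c)\beta(d)\alpha(d)^{-1}=\Sigma_0(\alpha(c)).
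$$
Hence there is a representation $\Sigma$ of $G$ that agrees with $\Sigma_0$ on $A$, and satisfies $\Sigma(b)=U\Sigma_0(b)U^*$ for $b\in B$, respectively $\Sigma(t)=U\Sigma_0(\tilde t)$.

For a unit vector $\xi\in H$, compressing $\Sigma$ by $\xi\otimes1$ gives a ucp map $\Phi_\xi\colon C^*(G)\to C^*(\Gamma)$. The homomorphism that $q$ induces on adjointable operators sends $U$ to $1$, and so sends $\Sigma(g)$ to $\pi(g)\otimes g$. Therefore
$$
q(\Phi_\xi(g))=\langle\pi(g)\xi,\xi\rangle\,g .
$$
Now let $\xi$ be almost invariant, and apply Lemma \ref{factor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm B}]
Clearly (2) implies (1). Assume (1), and choose a surjection from a free group onto $G$. It splits asymptotically by Corollary \ref{E splits}. Theorem \ref{regular} gives (3), and Theorem \ref{transfer} shows that $G$ is a-T-menable with $\Lambda(G)=1$.

Finally, consider the class of groups for which (3) implies (2). It contains the trivial group. Condition (3) passes to subgroups, so this class is closed under (E1) by Proposition \ref{converse}, and under (E2) and (E3) by Lemma \ref{easy LP}. It therefore contains $\E$.
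\end{proof}

\section{Graphs of amenable groups and invariant means}\label{sec means}

Fix a countable connected graph of groups with fundamental group $G$. An edge $e$ has ends $e^-$ and $e^+$, and comes with embeddings $\alpha_e\colon G_e\to G_{e^-}$ and $\beta_e\colon G_e\to G_{e^+}$. We use the same letters for the induced embeddings of von Neumann algebras.

If a representation is regular on $C$, then each of its unit vectors defines a normal state on $L(C)$. The next lemma glues representations whose states nearly match.

\begin{lemma}\label{glue}
Suppose that for each vertex $v$ and each $n$ we have a separable representation $\pi_{v,n}$ of $G_v$ and a unit vector $\xi_{v,n}$ such that:
\begin{enumerate}
\item $\pi_{v,n}$ is regular on each edge group at $v$;
\item $\|\pi_{v,n}(g)\xi_{v,n}-\xi_{v,n}\|\to0$ for each $g\in G_v$;
\item for each $e$, the norm distance between the states on $L(G_e)$ defined by $\xi_{e^-,n}$ and $\xi_{e^+,n}$ tends to zero.
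\end{enumerate}
Then $G$ has a representation with almost invariant vectors that is regular on every edge group.
\end{lemma}

\begin{proof}
Fix $n$ and omit it. Add infinitely many copies of the regular representation to each $\pi_v$, and call the resulting space $H_v$.

Consider an end $v$ of an edge $e$, and let $\omega$ be the state on $L(G_e)$ defined by $\xi_v$. Let $\omega^{1/2}\in\ell^2(G_e)$ be its representing vector in the positive cone. There is a $G_e$-equivariant unitary $H_v\to\ell^2(G_e)\otimes\ell^2$ that sends $\xi_v$ to $\omega^{1/2}\otimes\delta_1$. Indeed, the two cyclic subspaces are equivalent by uniqueness of the GNS construction. Each orthogonal complement both contains and is contained in a countably infinite multiple of the regular representation, so the complements are equivalent too.

Combining the two ends gives a unitary $U_e\colon H_{e^+}\to H_{e^-}$ with
$$
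\pi_{e^-}(\alpha_e(c))\,U_e=U_e\,\pi_{e^+}(\beta_e(c))\qquad(c\in G_e).
$$
By the Powers--St\o rmer inequality, $\|U_e\xi_{e^+}-\xi_{e^-}\|^2$ is at most the distance in (3).

Realize $G$ as the group of loops $g_0e_1^{\pm1}g_1\cdots e_k^{\pm1}g_k$ at a base vertex $v_0$, subject to the relations $\alpha_e(c)e=e\beta_e(c)$. Replacing $g_i\in G_v$ by $\pi_v(g_i)$ and $e_i$ by $U_{e_i}$ defines a representation of $G$ on $H_{v_0}$. Its restriction to a conjugate of $G_v$ is equivalent to $\pi_v$, so it is regular on edge groups. By the triangle inequality, any fixed loop moves $\xi_{v_0}$ by an amount that tends to zero with $n$. The direct sum over $n$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm A}]
The group $G$ is in $\E$. By Theorem \ref{thm B}, conditions (1) and (2) are equivalent and imply (3).

Assume (3). Choose finitely supported functions $\varphi_n\to1$ with $\|\varphi_n\|_\cb\leq1$. Write $\varphi_n(x^{-1}y)=\langle\xi_n(y),\eta_n(x)\rangle$ with vectors of norm at most one. For $t\in G$ we have
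$$
\sup_x\|\xi_n(xt)-\eta_n(x)\|^2\leq2-2\operatorname{Re}\varphi_n(t)\to0 .
$$
Using this for $t$ and for $1$, we see that $\xi_n(xt)-\xi_n(x)$ and $\eta_n(xt)-\eta_n(x)$ tend to zero uniformly in $x$. Since $\varphi_n(t^{-1}x^{-1}yt)=\langle\xi_n(yt),\eta_n(xt)\rangle$, it follows that
\begin{equation}\label{conjugation}
\|\varphi_n(t^{-1}\,\cdot\,t)-\varphi_n\|_\cb\to0 .
\end{equation}

If $A\leq G$ is amenable and $\varphi$ is finitely supported, then the normal functional $\lambda(a)\mapsto\varphi(a)$ on $L(A)$ has norm at most $\|\varphi\|_\cb$. Indeed, its restriction to $C^*_r(A)$ is the multiplier defined by $\varphi|_A$, followed by the trivial character.

Embed the vertex groups in $G$ using a maximal tree, and fix a free ultrafilter. Let $m_v$ be the weak$^*$ limit along it of the functionals that the $\varphi_n$ define on $L(G_v)$. Then $\|m_v\|\leq1$ and $m_v(\lambda(g))=1$ for all $g\in G_v$, so $m_v$ is an invariant mean. For each edge there is $t_e\in G$ with $\beta_e(c)=t_e^{-1}\alpha_e(c)t_e$. Now \eqref{conjugation}, together with the norm estimate for $A=\alpha_e(G_e)$, gives $m_{e^-}\circ\alpha_e=m_{e^+}\circ\beta_e$. This proves (4).

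Assume (4). Fix finitely many edges $e$, and finitely many pairs $(v,g)$ with $g\in G_v$. As $(\omega_v)$ ranges over families of normal states on the algebras $L(G_v)$, the tuples
$$
\Big((\omega_{e^-}\circ\alpha_e-\omega_{e^+}\circ\beta_e)_e,\ (\omega_v(\lambda(g))-1)_{(v,g)}\Big)
$$
form a convex subset of a finite direct sum of preduals $L(G_e)_*$ and copies of $\mathbb C$. Normal states are weak$^*$ dense among all states, so by (4) its weak closure contains zero. By convexity, so does its norm closure. Every normal state on $L(G_v)$ is a vector state on $\ell^2(G_v)$. Hence Lemma \ref{glue} applies with $\pi_{v,n}=\lambda_{G_v}$, and Proposition \ref{converse} gives (2).
\end{proof}

For example, if $A$ and $B$ are amenable, then $A*_CB$ has the LLP exactly when some invariant mean on $L(A)$ agrees on $L(C)$ with some invariant mean on $L(B)$. In particular, every double $A*_CA$ of an amenable group has the LP. We give three more applications.

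\begin{corollary}\label{by free}
Let $G$ have an amenable normal subgroup $K$ with free quotient. Then $G$ has the LLP if and only if it is weakly amenable.
\end{corollary}

\begin{proof}
The group $G$ comes from a graph of groups with one vertex, in which all groups equal $K$. So the LLP implies weak amenability by Theorem \ref{thm A}.

Conversely, Ozawa \cite[Theorem A]{Ozawa} showed that weak amenability gives a mean on $K$ that is invariant under left translation by $K$ and under conjugation by $G$. By Day's convexity argument, there are unit vectors in $\ell^2(K)$ that are almost invariant for both actions. A weak$^*$ limit of their vector states is an invariant mean on $L(K)$ that is fixed under conjugation by $G$. This is condition (4) of Theorem \ref{thm A}.
\end{proof}

\begin{example}\label{lamplighter}
The group $(\Z/2)\wr F_2$ is not weakly amenable \cite{Ozawa}, so it fails the LLP. It is nevertheless a-T-menable \cite{CSV} and exact, and it does not contain $F_2\times F_2$.
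\end{example}

\begin{corollary}
Let $G$ be the fundamental group of a finite graph of groups in which every vertex and edge group is $\Z^d$. Then $G$ has the LLP if and only if it is a-T-menable, if and only if the image of its modular homomorphism $G\to GL_d(\mathbb R)$ has amenable closure.
\end{corollary}

\begin{proof}
Cornulier and Valette \cite{CV} showed that the last two conditions are both equivalent to $\Lambda(G)=1$. Apply Theorem \ref{thm A}.
\end{proof}

The groups in the final corollary include all tubular groups, and all graphs of finitely generated free groups with infinite cyclic edge groups. Their a-T-menability is due to Carette, Wise and Woodhouse \cite{CWW}.

\begin{corollary}
Let $G$ be the fundamental group of a countable connected graph of groups with infinite cyclic edge groups, and with vertex groups of the form $F_k\times\Z^d$, where $0\leq k,d<\infty$. Then $G$ has the LP, and $\Lambda(G)=1$.
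\end{corollary}

\begin{proof}
The vertex groups have the LP, and $G$ is in $\E$. By Proposition \ref{converse} and Theorem \ref{thm B}, it suffices to check the hypotheses of Lemma \ref{glue}.

The standard word length $\ell$ on a vertex group is conditionally negative definite \cite{Haa79}. So
$$
\psi_n=\frac1n\int_n^{2n}\exp(-e^{-s}\ell)\,ds
$$
is positive definite, and $\psi_n\to1$ pointwise. Let $(\pi_{v,n},\xi_{v,n})$ be its GNS pair.

For $g\neq1$ there are $a\geq1$ and $b\geq0$ with $\ell(g^j)=a|j|+b$ for all $j\neq0$. Thus $j\mapsto\psi_n(x^{-1}g^jx)$ is summable for every $x$. So each vector $\pi_{v,n}(x)\xi_{v,n}$ has absolutely continuous spectral measure for $\pi_{v,n}(g)$, and $\pi_{v,n}$ is regular on $\langle g\rangle$.

Let $\nu_u$ be the Poisson measure on the circle with Fourier coefficients $e^{-u|j|}$. The function $j\mapsto\exp(-u\ell(g^j))$ is the Fourier transform of $e^{-ub}\nu_{au}+(1-e^{-ub})\,\mathrm{Leb}$. Substitute $u=e^{-s}$, and shift $s$ by $\log a$. This shows that the state of $\xi_{v,n}$ on $L(\langle g\rangle)$ is within $2be^{-n}+2(\log a)/n$ of
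$$
\frac1n\int_n^{2n}\nu_{e^{-s}}\,ds .
$$
This last state depends on neither $v$ nor $g$, which gives condition (3) of the lemma.
\end{proof}

\section{Questions}\label{sec questions}

\begin{enumerate}
\item Does the LLP imply a-T-menability for all countable groups? By Theorem \ref{transfer}, no free presentation of a counterexample can split asymptotically. So the method of this paper gives no further information about such a group.

\item Does the LLP imply weak amenability for all countable groups? This would strengthen the exactness asked for in \cite{BEW}. Unlike a positive answer to the previous question, it would not rule out hyperbolic groups with property (T).

\item Does $\Lambda(G)=1$ imply the LLP for every $G$ in $\E$? Theorem \ref{thm A} proves this for a single splitting with amenable vertex groups. Outside $\E$ the implication fails for $F_2\times F_2$, by \cite{Ioana,Roydor}.
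\end{enumerate}

\end{document}
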